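\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Aff}{\mathbb A}
\newcommand{\fX}{\mathfrak X}\newcommand{\fY}{\mathfrak Y}
\newcommand{\fM}{\mathfrak M}\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}\newcommand{\fS}{\mathfrak S}
\newcommand{\fW}{\mathfrak W}\newcommand{\fN}{\mathfrak N}
\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\bR}{\mathbf R}
\newcommand{\BM}{\mathrm{BM}}\newcommand{\sst}{\mathrm{ss}}
\newcommand{\crit}{\mathrm{c}}\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\tp}{\tilde p}\newcommand{\tq}{\tilde q}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Map}{Map}
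\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gys}{gys}\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Surface CoHA and critical CoHA]{The two cohomological Hall algebras of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35; Secondary 14D23, 14J60, 14F43}
\keywords{Hall algebra, dimensional reduction, local surface, PBW theorem.}

\begin{abstract}
A smooth complex surface $S$ has two cohomological Hall algebras. Kapranov and Vasserot defined one on the Borel--Moore homology of the stack of sheaves on $S$, using virtual pullbacks. Kinjo, Park and Safronov defined the other on the vanishing cycle cohomology of the stack of sheaves on the threefold $\Tot(K_S)$, using hyperbolic localization. We prove that dimensional reduction identifies the two products, up to a nonzero constant on each pair of connected components. The same holds for Hall induction on any quasi-smooth stack exhausted by quotient stacks. From this we obtain a Poincar\'e--Birkhoff--Witt theorem for the Hall algebra of all coherent sheaves on an arbitrary smooth projective surface. The generators come from the BPS cohomology of the Vafa--Witten moduli spaces.
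\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns two cohomological Hall algebras (CoHA) attached to a smooth quasi-projective complex surface $S$. One is built from sheaves on $S$ and belongs to the theory of instantons. The other is built from sheaves on the Calabi--Yau threefold $X=\Tot(K_S)$ and belongs to Donaldson--Thomas theory.

The first algebra is due to Kapranov and Vasserot \cite{KV}. Let $\fM=\coprod_{\alpha\in\Lambda}\fM_\alpha$ be the stack of coherent sheaves on $S$ with proper support, decomposed into connected components. The algebra is
\[
\cH(S)=\bigoplus_{\alpha}\cH_\alpha,\qquad \cH_\alpha=H^{\BM}_*(\fM_\alpha,\Q).
\]
Its product $*$ is a virtual pullback to the stack of extensions, followed by a proper pushforward. Much is known about it for zero-dimensional sheaves \cite{KV,MMSV} and for symplectic surfaces \cite{DHS,DHKSV}. For a general surface the stack $\fM$ is very singular and has no symplectic structure, and these results do not apply.

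The second algebra is a global form of the critical CoHA of Kontsevich and Soibelman \cite{KS}. Let $\fX$ be the stack of sheaves on $X$ with proper support, and $\varphi$ its Donaldson--Thomas perverse sheaf. Kinjo, Park and Safronov \cite{KPS} constructed a product $*^{\crit}$ on $\cH^{\crit}(X)=\bigoplus_\alpha H^*(\fX_\alpha,\varphi)$ by hyperbolic localization. Descombes \cite{De} found the same mechanism independently.

Yang and Zhao \cite{YZ} compared the analogous algebras for the preprojective algebra of a quiver. They showed that Davison's dimensional reduction \cite{D} matches the two products up to a sign. For a surface, Kinjo \cite{Ki} constructed an isomorphism of vector spaces $\delta\colon\cH^{\crit}(X)\to\cH(S)$. Its compatibility with the products is stated as an expectation in \cite[\S1.2]{Ki} and in the introduction of \cite{KPS}. It does not follow from a local computation. The critical product is glued from charts as a morphism of perverse sheaves, but the virtual pullback is a morphism in a derived category, and such morphisms are not determined locally.

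\begin{thm}[Theorem \ref{thm:surface}]\label{A}
For every smooth quasi-projective surface $S$ there are constants $\epsilon(\alpha,\beta)\in\Q^\times$ such that
\[
\delta(x*^{\crit}y)=\epsilon(\alpha,\beta)\,\delta(x)*\delta(y)
\]
for all $x\in H^*(\fX_\alpha,\varphi)$ and $y\in H^*(\fX_\beta,\varphi)$.
\end{thm}

Some constants must appear, since $*^{\crit}$ itself changes by signs when the orientation data are changed. Remark \ref{rem:sign} explains why $\epsilon=\pm1$ for the usual normalizations. Theorem \ref{A} is a case of Theorem \ref{thm:compare}, which holds at the level of sheaves for every quasi-smooth stack exhausted by quotient stacks.

The comparison lets us use stability on $X$ to describe $\cH(S)$. Let $S$ be projective. In \S\ref{subsec:stab} we refine Gieseker stability so that no genericity of the polarization is needed. Let $\fX^{\sst}_\alpha$ be the semistable locus. It parametrizes pairs $(E,\phi\colon E\to E\otimes K_S)$, as in Vafa--Witten theory \cite{TT}. Put $\cV_\alpha=H^*(\fX_\alpha^{\sst},\varphi)$. By \cite{BDIKP}, this space contains a subspace $\BPS_\alpha\otimes\Q[u]$ with $\BPS_\alpha$ finite-dimensional.

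\begin{thm}[Theorem \ref{thm:PBW}]\label{B}
Let $S$ be any smooth projective surface, with any polarization.
\begin{enumerate}
\item The map $\cH_\alpha\to\cV_\alpha$ given by $\delta^{-1}$ and restriction is surjective.
\item For any choice of graded sections of these maps, the product $*$ gives an isomorphism
\[
\prod_{(\alpha_1,\dots,\alpha_k)}\cV_{\alpha_1}\otimes\dots\otimes\cV_{\alpha_k}\iso H_*^{\BM}(\fM_\alpha,\Q),
\]
where the product runs over the Harder--Narasimhan types of $\alpha$.
\item Lift a homogeneous basis of $\bigoplus_\alpha\BPS_\alpha\otimes\Q[u]$ to $\cH(S)$, and order it by decreasing slope. The ordered monomials in which no odd generator is repeated form a topological basis of $\cH(S)$.
\end{enumerate}
\end{thm}

A semistable pair $(E,\phi)$ can have $E$ unstable, for instance when $K_S$ is ample. So the map in (1) is in general not the restriction to an open substack of $\fM$, and the decomposition in (2) uses the threefold in an essential way.

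The proof of Theorem \ref{A} has three ingredients. First, the endomorphisms of a dualizing complex are locally constant scalars. Hence the particular isomorphism constructed in \cite{KPS} does not matter, and it is enough to factor the virtual pullback through one canonical morphism. Second, such a factorization can be tested on an affine bundle, and after passing to affine bundles the stack is cut out by global equations. Third, in that situation we obtain the factorization from the Borel--Moore homology of a family of real half-spaces. The general lemmas needed for this are in Appendix \ref{app}.

\subsection*{Earlier work}
The theorem of \cite{YZ} was also obtained by Ren and Soibelman, with a corrected version proved by Davison in the appendix to \cite{RS}. Khan and Kinjo \cite{KK} announced a different construction of a product on $\cH^{\crit}(X)$. It uses derived microlocalization and is designed to refine $*$; we do not use it. Lemma \ref{lem:half} is related to the Euler class computations in \cite{YZ} and to Kinjo's description of virtual classes \cite{Ki2}. For symplectic surfaces, Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV} pass between the two theories by dimensional reduction. They prove the surjectivity in Theorem \ref{B}(1) and a Milnor--Moore theorem, so our results overlap with theirs in that case.

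The model for Theorem \ref{B} is the work of Davison and Meinhardt \cite{DM} on quivers with potential. Within a single slope we use the PBW theorem of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP}. Across slopes we adapt the argument of Atiyah and Bott \cite{AB}. Wall-crossing formulas in the Grothendieck group were derived from hyperbolic localization in \cite{De}.

\section{Two Hall inductions}

Stacks are derived Artin stacks, locally of finite presentation over $\C$, with affine diagonal. Sheaves are complexes of $\Q$-vector spaces in the analytic topology, and all functors are derived. A stack and its classical truncation have the same sheaves.

We write $\omega_\fW$ for the dualizing complex, so that $H_i^{\BM}(\fW)=H^{-i}(\fW,\omega_\fW)$. For a closed subset $C\subset\fW$ we regard $\omega_C$ as the complex $\mathcal{H}om(\Q_C,\omega_\fW)$ on $\fW$. Then $f^!\omega_C=\omega_{f^{-1}C}$, and an inclusion $C\subset C'$ induces $\omega_C\to\omega_{C'}$. We also use this for closed semialgebraic subsets of quotient stacks, in the equivariant derived category. Verdier duality gives
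\begin{equation}\label{eq:rigid}
\End(\omega_\fW)=H^0(\fW,\Q).
\end{equation}

\begin{definition}
A \emph{quotient stack} is a stack $[\bR/G]$, where $G$ is connected reductive and $\bR$ is a derived scheme whose truncation is quasi-affine of finite type. A stack is \emph{admissible} if all its quasi-compact open substacks are quotient stacks.

A \emph{chart} is a stack $[Z(s)/G]$ of the following kind. There are representations $V,W$ of $G$, an invariant affine open subset $U\subset V$, and an equivariant map $s\colon U\to W$ with derived zero locus $Z(s)$.
\end{definition}

\subsection{Induction in Borel--Moore homology}
For a stack $\fY$ put $\fY_0=\Map(B\Gm,\fY)$ and $\fY_+=\Map([\Aff^1/\Gm],\fY)$. These are the stacks of graded and of filtered points \cite[\S1]{HL}. They form a correspondence
\[
\fY_0\xleftarrow{\ q\ }\fY_+\xrightarrow{\ p\ }\fY,
\]
and $q$ is a bijection on connected components. If $\fY'\subset\fY$ is open, then $\fY'_0\subset \fY_0$ is open and $\fY'_+=q^{-1}(\fY'_0)$.

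For $\fY=[R/G]$, the correspondence is the disjoint union of $[R_0/L]\leftarrow[R_+/P]\to[R/G]$ over the conjugacy classes of cocharacters $\lambda$ of $G$. Here $R_0$ and $R_+$ are the fixed and attracting loci of $\lambda$, and $L\subset P$ are its Levi and parabolic subgroups. For a representation $V$ we write $V_{>0}$, $V_{\geq0}$ and so on for the sums of $\lambda$-weight spaces.

Let $\fY$ be quasi-smooth, of virtual dimension $n$. On $\fY_0$ its tangent complex splits into parts of negative, zero and positive weight. Call their ranks $n_-,n_0,n_+$. Then $\fY_0$ is quasi-smooth of virtual dimension $n_0$, and $q$ is quasi-smooth of relative virtual dimension $n_+$. By \cite{Kh} there is a Gysin morphism
\[
\gys_q\colon q^*\omega_{\fY_0}[2n_+]\longrightarrow\omega_{\fY_+},
\]
which induces the virtual pullback $q^!$. Gysin morphisms are compatible with composition. For a smooth map the Gysin morphism is Poincar\'e duality. For the inclusion of the derived zero locus of a section, it is the cap product with the localized Euler class.

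On a component of $\fY_+$ on which $p$ is proper, the \emph{Hall induction} is the map $m=p_*q^!$ in Borel--Moore homology.

\subsection{Induction in critical cohomology}\label{subsec:facts}
Let $\fX=T^*[-1]\fY$, with its affine projection $\pi\colon\fX\to\fY$. This stack is $(-1)$-shifted symplectic and has a canonical orientation. It therefore carries a perverse sheaf $\varphi=\varphi_\fX$ \cite{BBBJ}. We have $\fX_0=T^*[-1]\fY_0$ and a commutative diagram
\[
\begin{array}{ccccc}
\fX_0&\xleftarrow{\ \tq\ }&\fX_+&\xrightarrow{\ \tp\ }&\fX\\[2pt]
{\scriptstyle\pi_0}\big\downarrow\phantom{\scriptstyle\pi_0}&&
{\scriptstyle\pi_+}\big\downarrow\phantom{\scriptstyle\pi_+}&&
{\scriptstyle\pi}\big\downarrow\phantom{\scriptstyle\pi}\\[2pt]
\fY_0&\xleftarrow{\ q\ }&\fY_+&\xrightarrow{\ p\ }&\fY.
\end{array}
\]
We use three known facts.
\begin{enumerate}
\item[(F1)] There is an isomorphism $\delta\colon\pi_*\varphi\iso\omega_\fY[-n]$. This is the Verdier dual of the main theorem of \cite{Ki}. We write $\delta_0$ for such an isomorphism on $\fY_0$.

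\item[(F2)] Let $\fY'\to\fY$ be smooth and representable. Then $T^*[-1]\fY'$ has the same truncation as $\fX\times_\fY\fY'$, and its perverse sheaf is a shift of the pullback of $\varphi$. If $\fY$ is a chart, then $\fX$ is the critical locus of $w(x,\xi)=\langle s(x),\xi\rangle$ on $[U\times W^\vee/G]$, and $\varphi$ is the perverse sheaf of vanishing cycles of $w$. See \cite[\S\S2--4]{Ki}. The last statement may be checked on $U\times W^\vee$, since $G$ is connected.

\item[(F3)] There is an isomorphism $\zeta\colon\varphi_{\fX_0}[n_+-n_-]\iso\tq_*\tp^!\varphi$. This is \cite[Theorem B]{KPS}; the shift is the virtual dimension of $\fX_+$.
\end{enumerate}
In \cite{KPS} the stack $\fX_0$ has the orientation induced from $\fX$. This is isomorphic to its canonical orientation. Indeed, it is obtained by dividing $\det\mathbb L_\fY$ by the determinant of the positive part of $\mathbb L_\fX$, and this removes exactly the nonzero weights of $\mathbb L_\fY$.

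The map $\iota\colon\fX_+\to\fY_+\times_\fY\fX$ is a closed immersion, because $\pi$ is affine. Indeed, a section of an affine morphism over $\Gm$ has at most one extension to $\Aff^1$, and the existence of an extension is a closed condition. So $\tp$ is proper wherever $p$ is proper. On such a component, the \emph{critical Hall induction} is
\[
m^{\crit}\colon H^{*+n_+-n_-}(\fX_0,\varphi_{\fX_0})\xrightarrow{\ \zeta\ }H^*(\fX_+,\tp^!\varphi)\longrightarrow H^*(\fX,\varphi),
\]
where the second map comes from the counit $\tp_*\tp^!\to\mathrm{id}$.

\subsection{Comparison of the two inductions}
The counit $\iota_*\iota^!\to\mathrm{id}$ and base change give a natural transformation $\ex\colon\pi_{+*}\tp^!\to p^!\pi_*$. Define
\begin{align*}
c&=p^!\delta\circ\ex\colon\ \pi_{+*}\tp^!\varphi\longrightarrow\omega_{\fY_+}[-n],\\
\eta&=\pi_{0*}\zeta\circ\delta_0^{-1}\colon\ \omega_{\fY_0}[2n_+-n]\iso q_*\pi_{+*}\tp^!\varphi.
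\end{align*}
For the shift in $\eta$ we used $n_+-n_--n_0=2n_+-n$. The following theorem is proved in \S\ref{sec:proof}.

\begin{theorem}\label{thm:compare}
Let $\fY$ be quasi-smooth and admissible. Let $\delta,\delta_0,\zeta$ be any isomorphisms as in {\rm(F1)} and {\rm(F3)}. There is a locally constant function $\epsilon\colon\fY_0\to\Q^\times$ with the following properties.
\begin{enumerate}
\item The morphism $q_*c\circ\eta$ is adjoint to $\epsilon\cdot\gys_q[-n]$.
\item On every component on which $p$ is proper, $\delta\circ m^{\crit}=\epsilon\cdot m\circ\delta_0$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:compare}}\label{sec:proof}

\subsection{Reduction to a factorization}
The main step is the next proposition, proved in \S\ref{subsec:factor}. It does not involve $\zeta$.

\begin{prop}\label{prop:factor}
Let $\fY$ be a quasi-smooth quotient stack.
\begin{enumerate}
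\item There is a morphism $\vartheta\colon q^*\omega_{\fY_0}[2n_+-n]\to\pi_{+*}\tp^!\varphi$ with $c\circ\vartheta=\gys_q[-n]$.
\item The morphism $\gys_q$ is nonzero on every connected component of $\fY_+$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Let $\kappa\colon q^*\omega_{\fY_0}[2n_+]\to\omega_{\fY_+}$ be the morphism adjoint to $(q_*c\circ\eta)[n]$.

Suppose first that $\fY$ is a quotient stack. Let $\theta$ be adjoint to $\vartheta$. It has the same source and target as the isomorphism $\eta$. By \eqref{eq:rigid}, $\theta=f\eta$ for a locally constant function $f\colon\fY_0\to\Q$. Hence $\gys_q=f\kappa$. By Proposition \ref{prop:factor}(2), the function $f$ vanishes nowhere. For the same reason, $\epsilon=f^{-1}$ is the only locally constant function with $\kappa=\epsilon\gys_q$.

In general, apply this to every quasi-compact open substack $\fY'\subset\fY$. By uniqueness, the resulting functions glue to a function $\epsilon$ on $\fY_0$. The morphism $\kappa-\epsilon\gys_q$ then vanishes on each $\fY'_+$. For any complex $\cK$ on $\fY_+$ we have
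\[
\Hom(\cK,\omega_{\fY_+})=H^0_c(\fY_+,\cK)^\vee=\varprojlim_{\fY'}H^0_c(\fY'_+,\cK)^\vee=\varprojlim_{\fY'}\Hom(\cK|_{\fY'_+},\omega_{\fY'_+}),
\]
because cohomology with compact support commutes with filtered unions of open substacks. Thus $\kappa=\epsilon\gys_q$, which is (1).

For (2), factor $\tp$ as $\iota$ followed by the base change of $p$. This shows that $\pi_*$ of the counit $\tp_*\tp^!\varphi\to\varphi$ is the composition
\[
p_*\pi_{+*}\tp^!\varphi\xrightarrow{\ p_*\ex\ }p_*p^!\pi_*\varphi\longrightarrow\pi_*\varphi .
\]
Under $\delta$, the last arrow is the proper pushforward in Borel--Moore homology. Now take cohomology and apply (1).
\end{proof}

\subsection{Proof of Proposition \ref{prop:factor}}\label{subsec:factor}
We omit shifts in this proof. This is harmless: if $c\circ\vartheta=\gys_q$ in the graded space of morphisms, then the component of $\vartheta$ of the required degree satisfies the same equation. By \eqref{eq:rigid}, a change of $\delta$ multiplies $c$ by an invertible locally constant function. So the proposition does not depend on the choice of $\delta$.

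\medskip
{\bf Step 1.} We reduce to a chart. Let $a\colon\fY'\to\fY$ be an affine bundle, that is, a torsor under a vector bundle. We use primes for the objects attached to $\fY'$.

For an affine scheme $T$, vector bundles on $T\times B\Gm$ and on $T\times[\Aff^1/\Gm]$ have no higher cohomology, and their direct images on $T$ are vector bundles. Hence the induced maps $a_0\colon\fY'_0\to\fY_0$ and $a_+\colon\fY_+'\to\fY_+$ are affine bundles. In particular, $a_+^!$ is fully faithful.

Mapping stacks preserve fibre products, so $\fX'_+$ and $\fX_+\times_{\fY_+}\fY'_+$ have the same truncation. By (F2) and base change we may take $\delta'=a^!\delta$, and then $c'=a_+^!c$. From $qa_+=a_0q'$ and the smoothness of $a_0$ and $a_+$ we also get $\gys_{q'}=a_+^!\gys_q$. Therefore both assertions for $\fY'$ imply those for $\fY$. By Lemma \ref{lem:chart}, we may assume that $\fY=[Z(s)/G]$ is a chart.

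\medskip
{\bf Step 2.} We describe $\gys_q$. Fix a cocharacter $\lambda$ and work on the corresponding components. Put $\fU=[U/G]$. Since $U$ is open and invariant, $U_+=U_0\times V_{>0}$. The map $\fU_+=[U_+/P]\to\fU_0=[U_0/L]$ is smooth.

By equivariance, $s$ maps $U_+$ to $W_{\geq0}$, and its component in $W_0$ is pulled back from $U_0$. The stack $\fY_0$ is the derived zero locus of $s\colon U_0\to W_0$ in $\fU_0$, and $\fY_+$ is that of $s\colon U_+\to W_{\geq0}$ in $\fU_+$. Let
\[
B=\fY_0\times_{\fU_0}\fU_+,\qquad r=\dim W_{>0}.
\]
On $B$ the map $s$ is a section of the bundle with fibre $W_{>0}$, and its derived zero locus is $\fY_+$. The pullback of $\omega_{\fY_0}$ to $B$ is $\omega_B$. By adjunction for the closed immersion $\fY_+\subset B$, a morphism from $q^*\omega_{\fY_0}$ to a complex on $\fY_+$ is the same as a morphism from $\omega_B$ to that complex. In these terms, $\gys_q$ is the cap product
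\[
s^!\colon\omega_B\longrightarrow\omega_{\fY_+}
\]
with the localized Euler class of this section.

The composition of $s^!$ with $\omega_{\fY_+}\to\omega_B$ is multiplication by the Euler class $e(W_{>0})$. By Lemma \ref{lem:AB}, it is injective on $H^{\BM}_*(B)\cong H_*^{\BM}(\fY_0)$. Every component of $\fY_0$ has a nonzero fundamental class. This proves (2).

\medskip
{\bf Step 3.} We choose $\delta$. Let $\fV=[U\times W^\vee/G]$, with projection $\rho\colon\fV\to\fU$, and let
\[
A=\{\Real w\leq0\}\subset\fV.
\]
By (F2) and the description of vanishing cycles as local cohomology \cite[Exercise VIII.13]{KaS}, we have $\varphi=\omega_A|_{w^{-1}(0)}$. So there are morphisms
\[
\omega_{\rho^{-1}\fY}\longrightarrow\omega_A\longrightarrow\varphi
\]
of complexes on $\fV$. Both become isomorphisms after applying $\rho_*$. For the first, this is Lemma \ref{lem:half}(1). For the second, note that both complexes are conic along the fibres of $\rho$. On conic complexes $\rho_*$ is the restriction to the zero section \cite[Proposition 3.7.5]{KaS}, and the zero section lies in $w^{-1}(0)$. We take for $\delta$ the composition
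\[
\rho_*\varphi\cong\rho_*\omega_A\cong\rho_*\omega_{\rho^{-1}\fY}\cong\omega_\fY.
\]

\medskip
{\bf Step 4.} We construct $\vartheta$. We have $\fV_+=[U_+\times(W^\vee)_{\geq0}/P]$, and $(W^\vee)_{\geq0}$ is the annihilator of $W_{>0}$. Let $\rho_+\colon\fV_+\to\fU_+$ be the projection. We keep the letters $p$ and $\tp$ for the maps $\fU_+\to\fU$ and $\fV_+\to\fV$. As closed subsets, $p^{-1}\fY=\fY_+$ and $\tp^{-1}\fX=\fX_+$. So $c$ can be computed from the transformation $\ex\colon\rho_{+*}\tp^!\to p^!\rho_*$ of the ambient stacks.

Let $N=\rho_+^{-1}(B)$. Over $B$ the section $s$ lies in $W_{>0}$, so $w\circ\tp$ vanishes on $N$. Hence $N\subset\tp^{-1}A$, and we obtain a morphism
\begin{equation}\label{eq:theta}
\omega_B\cong\rho_{+*}\omega_N\longrightarrow\rho_{+*}\tp^!\omega_A\longrightarrow\rho_{+*}\tp^!\varphi .
\end{equation}

Let $\rho'\colon[U_+\times W^\vee/P]\to\fU_+$ be the base change of $\rho$, and let $A'$ be the preimage of $A$ in its source. On the complex $\omega_A$, the transformation $\ex$ is induced by the inclusion $A'\cap\fV_+\subset A'$. By the naturality of $\ex$ and the choice of $\delta$, the composition of \eqref{eq:theta} with $c$ is therefore
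\[
\omega_B\cong\rho'_*\omega_N\longrightarrow\rho'_*\omega_{A'}\xleftarrow{\ \sim\ }\rho'_*\omega_{\rho'^{-1}\fY_+}\cong\omega_{\fY_+}.
\]
Both $N$ and $\rho'^{-1}\fY_+$ lie over $B$. By Lemma \ref{lem:half}(1), we may replace $A'$ by its part over $B$ without changing the composition. Lemma \ref{lem:half}(2), applied to $W_{>0}\subset W$, now shows that the composition is $(-1)^rs^!$. So $(-1)^r$ times \eqref{eq:theta} is the required morphism $\vartheta$. \qed

\begin{remark}\label{rem:sign}
On a chart, the isomorphisms constructed in \cite{Ki} and \cite{KPS} agree, locally and up to sign, with two natural maps. These are the isomorphism of Step 3 and the map by which vanishing cycles commute with hyperbolic localization. For the natural maps, $\eta$ is adjoint to \eqref{eq:theta}, and $\epsilon=(-1)^r$. So $\epsilon$ is a sign for the normalizations of \cite{Ki,KPS}. We do not use this below. We also do not compute the sign in general, as it depends on conventions for orientations.
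\end{remark}

\begin{example}
Let $s$ be the moment map on the representations of a doubled quiver, with dimension vector $v=v_1+v_2$. Then $W=\bigoplus_i\mathfrak{gl}_{v^i}$, and $w$ is the trace of the Ginzburg potential. For the cocharacter defining the Hall product, $r=\sum_iv_1^iv_2^i$. This recovers the sign $(-1)^{v_1\cdot v_2}$ by which the two products differ in \cite{YZ}. A torus action is included by enlarging $G$.
\end{example}

\section{Surface CoHA vs critical CoHA}

\subsection{The two multiplications}
Let $S$ be a smooth quasi-projective surface, and let $\fM$ be the derived stack of coherent sheaves on $S$ with proper support. It is quasi-smooth.

It is also admissible. To see this, we may replace $S$ by a smooth projective compactification. On a quasi-compact open substack, $H^0(E(l))$ and $H^0(E(l'))$ form vector bundles for $l'\gg l\gg0$. The frames of the first form an open subscheme of a Quot scheme, on which the determinant of the second is ample. So the space of frames of both bundles is quasi-affine.

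The stack $\fX=T^*[-1]\fM$ is the stack of sheaves with proper support on $X=\Tot(K_S)$ \cite[\S5]{Ki}. Equivalently, it is the stack of Higgs sheaves $(E,\phi\colon E\to E\otimes K_S)$. Put $\Lambda=\pi_0(\fM)=\pi_0(\fX)$. This is a monoid under direct sum, and we call its elements \emph{classes}.

A sequence of classes $\tau=(\alpha_1,\dots,\alpha_k)$ determines a component $\prod_i\fM_{\alpha_i}$ of the stack of graded points. Over it lies the stack of filtrations $0=E_0\subset\dots\subset E_k=E$ with $E_i/E_{i-1}$ of class $\alpha_i$. On this stack $p$ is proper, because Quot schemes are proper.

For $k=2$, the induction $m$ is the product $*$ of \cite{KV}; see \cite{PS} for the formulation with derived stacks. We write the subobject first. For general $k$, the induction $m$ is the iterated product, since Gysin morphisms compose and commute with proper pushforward. The product $*^{\crit}$ of \cite{KPS} is $m^{\crit}$ for $k=2$, after $\varphi_{\fX\times\fX}$ is identified with $\varphi\boxtimes\varphi$. This identification uses the Thom--Sebastiani isomorphism and strong orientation data refining the canonical orientation.

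\begin{theorem}\label{thm:surface}
For each $\tau$ there is a constant $\epsilon(\tau)\in\Q^\times$ such that
\[
\delta\big(m^{\crit}(x_1\boxtimes\dots\boxtimes x_k)\big)=\epsilon(\tau)\,\delta(x_1)*\dots*\delta(x_k)
\]
for all $x_i\in H^*(\fX_{\alpha_i},\varphi)$. In particular, if $\zeta$ is replaced by $\epsilon^{-1}\zeta$, then $\delta\colon\cH^{\crit}(X)\to\cH(S)$ is an isomorphism of algebras.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:compare} to $\fM$, with $\delta_0=\delta^{\boxtimes k}$ on the given component.
\end{proof}

Here, as usual, $\cH_\alpha$ is regarded as the cohomology of $\omega_{\fM_\alpha}[-n]$, with $n=-\chi_S(\alpha,\alpha)$. Exterior products follow the Koszul sign rule for this grading.

\subsection{Stability}\label{subsec:stab}
From now on $S$ is connected and projective, with a fixed polarization. Subobjects are always Higgs subsheaves. Write the Hilbert polynomial of a nonzero class $\alpha$ as
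\[
a_2(\alpha)\,t^2/2+a_1(\alpha)\,t+a_0(\alpha).
\]
The \emph{multiplicity} of $\alpha$ is the first nonzero number among $a_2,a_1,a_0$. Let $P_\alpha$ be the monic multiple of the Hilbert polynomial. We regard a monic polynomial of lower degree as larger, and compare those of equal degree at $t\gg0$.

Put $\nu(\alpha)=K_S\cdot c_1(\alpha)/\rk\alpha$ if $\rk\alpha>0$, and $\nu(\alpha)=0$ otherwise. The \emph{slope} of $\alpha$ is
\[
\mu(\alpha)=(P_\alpha,\nu(\alpha)),
\]
ordered lexicographically. It has the see-saw property. Harder--Narasimhan filtrations exist: take the Gieseker filtration, and refine each factor by $\nu$ within the finite length category of Gieseker semistable objects with the same $P_\alpha$.

Gieseker semistable Higgs sheaves with a given Hilbert polynomial form an open substack of finite type, which has a good moduli space \cite{Si}. Inside it, the $\mu$-semistable locus $\fX_\alpha^{\sst}$ is the semistable locus of a determinant line bundle, relative to that moduli space. The line bundle is attached to the $K$-theory class
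\[
\xi=\rk(\alpha)\big([K_S]-[\cO_S]\big)-(K_S\cdot c_1(\alpha))[\cO_x],
\]
for which $\chi(F\otimes\xi)=K_S\cdot(\rk(\alpha)c_1(F)-\rk(F)c_1(\alpha))$. By relative geometric invariant theory, $\fX^{\sst}_\alpha$ is open and has a good moduli space $g\colon\fX^{\sst}_\alpha\to M_\alpha$.

The reason for including $\nu$ is the Riemann--Roch formula
\[
\chi_X(E,F)=\chi_S(E,F)-\chi_S(F,E)=-K_S\cdot\big(\rk(E)c_1(F)-\rk(F)c_1(E)\big).
\]
The right side vanishes when $\mu(E)=\mu(F)$. For stable $E,F$ of equal slope, Serre duality then gives
\begin{equation}\label{eq:sym}
\dim\Ext^1_X(E,F)=\dim\Ext^1_X(F,E).
\end{equation}

\subsection{The algebra of one slope}
Put $\cV_\alpha=H^*(\fX_\alpha^{\sst},\varphi)$. For a slope $\mu$, let $\fN_\mu$ be the stack of semistable objects of slope $\mu$, together with zero. Its critical CoHA is $\cV_\mu=\Q\oplus\bigoplus_{\mu(\alpha)=\mu}\cV_\alpha$.

An extension of two objects of slope $\mu$ is semistable if and only if both are semistable. Hence restriction to the semistable locus respects $*^{\crit}$ on classes of slope $\mu$.

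The canonical orientation of a $(-1)$-shifted cotangent stack extends to commutative orientation data \cite[\S10.2]{BDIKP}. We use these data on $\fX$ and on its open substacks. The components of $\fN_\mu$ are quotient stacks of finite type with good moduli spaces, and they are orthogonal by \eqref{eq:sym}. So the PBW theorem of \cite{BDIKP} applies, in the following form.

\begin{theorem}[{\cite[\S10.2, Theorem 10.2.11]{BDIKP}}]\label{thm:BDIKP}
Let $\BPS_\alpha=H^*(M_\alpha,{}^{p}\mathcal H^1(g_*\varphi)[-1])$. This is a finite-dimensional subspace of $\cV_\alpha$. Let $u$ be the first Chern class of a line bundle on $\fX^{\sst}_\alpha$ on which scalar automorphisms act with nonzero weight. The perverse filtration of $\cV_\mu$ is multiplicative, and the associated graded algebra is the free supercommutative algebra on $\bigoplus_{\mu(\alpha)=\mu}\BPS_\alpha\otimes\Q[u]$.
\end{theorem}

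Parity is that of the cohomological degree. It follows that $\cV_\mu$ has a basis of ordered monomials in a homogeneous basis of the generators, with no odd generator repeated.

\section{The Harder--Narasimhan strata}

Fix a nonzero class $\alpha$. A \emph{type} is a sequence $\tau=(\alpha_1,\dots,\alpha_k)$ of nonzero classes with sum $\alpha$, with strictly decreasing slopes, and with every $\fX^{\sst}_{\alpha_i}$ nonempty. We write $\tau(E)$ for the Harder--Narasimhan type of a Higgs sheaf $E$.

\subsection{An order on types}
Since torsion sheaves are allowed, some care is needed to order the types so that initial segments are finite. Put
\[
d(\tau)=\sum_i\max(a_1(\alpha_i),0),\qquad h(\tau)=\sum_{\rk\alpha_i=0}\max(a_0(\alpha_i),0),\qquad|\tau|=d(\tau)+h(\tau).
\]
Choose a total order on nonzero classes that compares slopes first and multiplicities second. We order types first by $|\tau|$ and then lexicographically.

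\begin{lemma}\label{lem:order}
\begin{enumerate}
\item For each $C$, only finitely many types satisfy $|\tau|\leq C$.
\item Suppose that $E$ has a filtration whose sequence of classes is a type $\tau$. Then $\tau\leq\tau(E)$. Equality holds only for the Harder--Narasimhan filtration.
\item The substack $\fX_{\leq\tau}=\{E\mid\tau(E)\leq\tau\}$ of $\fX_\alpha$ is open and quasi-compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The numbers $a_2(\alpha_i)$ are nonnegative with fixed sum, and $\sum_i|a_1(\alpha_i)|\leq2C+|a_1(\alpha)|$. At most one $\alpha_i$ is zero-dimensional. So $k$ is bounded, and the pairs $(a_2(\alpha_i),a_1(\alpha_i))$ take finitely many values.

If $\rk\alpha_i=0$, then $a_0(\alpha_i)\leq C$. If $\rk\alpha_i>0$, let $F$ be the sheaf underlying a semistable object of class $\alpha_i$. Its maximal and minimal Mumford slopes are bounded in terms of $a_2$ and $a_1$ \cite[Lemma 3.3]{Si}. The Le Potier--Simpson estimate \cite[\S3.3]{HuL} then bounds $h^0(F)$ and $h^2(F)=h^0(F^\vee\otimes K_S)$. Thus every $a_0(\alpha_i)$ is bounded above. Their sum is fixed, so only finitely many Hilbert polynomials occur. Semistable objects with a given Hilbert polynomial are bounded, so only finitely many classes occur.

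(2) Let $F$ be a subobject of a semistable object of class $\beta$. Then $a_1(F)\leq\max(a_1(\beta),0)$. If $\rk\beta=0$, then also $a_0(F)\leq\max(a_0(\beta),0)$. If $\rk\beta>0$ and $\rk F=0$, then $F=0$. Intersecting a subobject $F\subset E$ with the Harder--Narasimhan filtration, we obtain
\[
a_1(F)\leq d(\tau(E)),\qquad\text{and}\qquad a_0(F)\leq h(\tau(E))\ \text{ if }\rk F=0.
\]
Since the slopes in $\tau$ decrease, $d(\tau)$ is the value of $a_1$ on some step of the given filtration. Likewise $h(\tau)$ is the value of $a_0$ on some step of rank zero. Hence $|\tau|\leq|\tau(E)|$.

Suppose that the given filtration $F_\bullet$ differs from the Harder--Narasimhan filtration $E_\bullet$. Dividing by their common initial part, we may assume $F_1\neq E_1$. Either $\mu(F_1)<\mu(E_1)$, or the slopes are equal and $F_1\subsetneq E_1$. In the second case $E_1/F_1$ has the same slope, so $F_1$ has smaller multiplicity than $E_1$. In both cases $\tau$ is lexicographically smaller than $\tau(E)$.

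(3) For a type $\tau'$, the objects admitting a filtration with classes $\tau'$ form a closed subset, since $\tp$ is proper. By (2), the complement of $\fX_{\leq\tau}$ is the union of these subsets over $\tau'>\tau$.

On a quasi-compact open substack, $|\tau(E)|$ is bounded. Indeed, $a_1$ is bounded above on subsheaves of members of a bounded family, and $a_0(F)\leq h^0(E)$ for a torsion subsheaf $F\subset E$. By (1) and (2), the union is locally finite, hence closed. Finally, $\fX_{\leq\tau}$ consists of iterated extensions of semistable objects of finitely many types. So it is quasi-compact.
\end{proof}

\subsection{Splitting of the stratification}
Consider the component of $\fX_+$ given by a type $\tau$. By Lemma \ref{lem:order}(2), on this component we have
\begin{equation}\label{eq:stratum}
\fS_\tau:=\tq^{-1}\Big(\prod_i\fX_{\alpha_i}^{\sst}\Big)=\tp^{-1}(\fX_{\leq\tau}).
\end{equation}
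The map $\tp\colon\fS_\tau\to\fX_{\leq\tau}$ is proper and representable, and its fibres have at most one point. It is thus a closed embedding of the underlying topological stacks. Its complement is $\fX_{<\tau}$. By (F3) and the K\"unneth formula we have, up to a shift,
\begin{equation}\label{eq:centre}
\zeta\colon\cV_{\alpha_1}\otimes\dots\otimes\cV_{\alpha_k}\iso H^*(\fS_\tau,\tp^!\varphi).
\end{equation}
The next proof follows \cite{AB}, with (F3) in place of the Thom isomorphism.

\begin{prop}\label{prop:split}
The following sequence is exact:
\[
0\longrightarrow H^*(\fS_\tau,\tp^!\varphi)\longrightarrow H^*(\fX_{\leq\tau},\varphi)\longrightarrow H^*(\fX_{<\tau},\varphi)\longrightarrow0.
\]
\end{prop}

\begin{proof}
It suffices to show that the natural map $H^*(\fS_\tau,\tp^!\varphi)\to H^*(\fS_\tau,\tp^*\varphi)$ is injective, since it factors through $H^*(\fX_{\leq\tau},\varphi)$. This can be checked on each connected component of $\fS_\tau$.

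The stack $\fX_{\leq\tau}$ is quasi-affine over a quasi-compact open substack of $\fM$. So its truncation is $[R/G]$, with $R$ invariant and locally closed in a representation $V$. Passing to the associated graded object preserves the Harder--Narasimhan type. Together with \eqref{eq:stratum}, this shows that $\fS_\tau$ is open and closed in $(\fX_{\leq\tau})_+$.

A component of $\fS_\tau$ therefore has the form $[R_+/P]$, where $R_+$ is the attracting set of a component $Z$ of the fixed locus of a cocharacter $\lambda$. Consider the embeddings
\[
R_+\xrightarrow{\ j\ }G\times_PR_+\xrightarrow{\ i\ }R,\qquad b=i\circ j,
\]
and let $\cK$ be the pullback of $\varphi$ to $R$. The map in question is
\begin{equation}\label{eq:nat}
H^*_L(R_+,j^*i^!\cK)\longrightarrow H^*_L(R_+,b^*\cK).
\end{equation}

The big cell of $G/P$ gives an $L$-stable neighbourhood $\mathfrak n^-\times R_+$ of $R_+$ in $G\times_PR_+$. On it the $G$-equivariant complex $i^!\cK$ is pulled back from $R_+$. Hence $b^!\cK=j^!i^!\cK$ is a shift of $j^*i^!\cK$. Under this identification, the natural map $b^!\cK\to b^*\cK$ induces $e(\mathfrak n^-)$ times \eqref{eq:nat}. So an element $x$ of the kernel of \eqref{eq:nat} also lies in the kernel of $H_L^*(R_+,b^!\cK)\to H_L^*(R_+,b^*\cK)$.

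Since $Z$ is open in the fixed locus of the closure of $R$, the set $R_+$ is open in $R\cap V_{\geq0}$. So in an $L$-stable open subset of $R$, it is the zero locus of the $L$-equivariant projection to $V_{<0}$. The localized Euler class of this projection gives a morphism $b^*\cK\to b^!\cK[2\dim V_{<0}]$. Its composition with $b^!\cK\to b^*\cK$ is multiplication by $e(V_{<0})$. Therefore $e(V_{<0})\,x=0$.

By (F3), the source of \eqref{eq:nat} is a shift of $H^*_L(Z,\varphi_{\fX_0})$, as a module over $H^*(BL)$. Since $\varphi_{\fX_0}$ is perverse, Lemma \ref{lem:AB} gives $x=0$.
\end{proof}

\section{Conclusions}

\subsection{The PBW theorem}
Let $\mathrm{res}\colon\cH_\alpha\to\cV_\alpha$ be $\delta^{-1}$ followed by restriction to $\fX^{\sst}_\alpha$. Direct products of graded spaces are taken degree by degree, after the shifts imposed by the multiplication.

We call a family of homogeneous elements of $\cH_\alpha$ a \emph{topological basis} if two conditions hold in each degree. Only finitely many of its members are nonzero on any given quasi-compact open substack. Every element is a unique, possibly infinite, linear combination of its members.

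\begin{theorem}\label{thm:PBW}
Let $S$ be a smooth polarized projective surface, and $\alpha$ a nonzero class.
\begin{enumerate}
\item The map $\mathrm{res}\colon\cH_\alpha\to\cV_\alpha$ is surjective.
\item Choose graded sections $\sigma\colon\cV_\beta\to\cH_\beta$ of $\mathrm{res}$ for all $\beta$. The maps
\[
x_1\otimes\dots\otimes x_k\longmapsto\sigma(x_1)*\dots*\sigma(x_k)
\]
sum to an isomorphism $\prod_\tau\cV_{\alpha_1}\otimes\dots\otimes\cV_{\alpha_k}\iso\cH_\alpha$, where $\tau$ runs over the types of $\alpha$.
\item For all $\beta$, lift a homogeneous basis of $\BPS_\beta\otimes\Q[u]$ to homogeneous elements of $\cH_\beta$. Order these lifts totally, with larger slopes first. The ordered $*$-monomials of class $\alpha$ in which no odd generator is repeated form a topological basis of $\cH_\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:order}, the $\fX_{\leq\tau}$ form a finite or infinite sequence of quasi-compact open substacks exhausting $\fX_\alpha$. By Proposition \ref{prop:split}, the restriction maps between their cohomologies are surjective. Hence
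\[
\cH_\alpha\cong H^*(\fX_\alpha,\varphi)=\varprojlim_\tau H^*(\fX_{\leq\tau},\varphi),
\]
and this space surjects onto each term of the limit. If $\fX^{\sst}_\alpha$ is nonempty, then $(\alpha)$ is the smallest type, by Lemma \ref{lem:order}(2). This proves (1).

Let $y=\sigma(x_1)*\dots*\sigma(x_k)$ be a product of type $\tau$. By Theorem \ref{thm:surface},
\[
\delta^{-1}(y)=\epsilon(\tau)^{-1}\,m^{\crit}\big(\delta^{-1}\sigma(x_1)\boxtimes\dots\boxtimes\delta^{-1}\sigma(x_k)\big).
\]
Both $\zeta$ and the counit of $\tp$ commute with restriction to open substacks. By \eqref{eq:stratum}, the restriction of $\delta^{-1}(y)$ to $\fX_{\leq\tau}$ is thus the image of
\[
\epsilon(\tau)^{-1}\zeta(x_1\otimes\dots\otimes x_k)\in H^*(\fS_\tau,\tp^!\varphi).
\]
In particular, $\delta^{-1}(y)$ vanishes on $\fX_{<\tau}$. By \eqref{eq:centre} and Proposition \ref{prop:split}, the products of type $\tau$ map isomorphically onto the kernel of $H^*(\fX_{\leq\tau},\varphi)\to H^*(\fX_{<\tau},\varphi)$. By induction, the products of all types $\leq\tau$ map isomorphically onto $H^*(\fX_{\leq\tau},\varphi)$. Passing to the limit proves (2).

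For (3), consider first the ordered monomials of class $\beta$ whose factors all have slope $\mu(\beta)$. By Theorem \ref{thm:surface}, the map $\mathrm{res}$ sends each of them to a nonzero multiple of the corresponding $*^{\crit}$-monomial. By Theorem \ref{thm:BDIKP}, these images form a basis of $\cV_\beta$. So these monomials define a section $\sigma$ of $\mathrm{res}$.

An arbitrary ordered monomial is, in a unique way, a product of such monomials with strictly decreasing slopes. The existence and uniqueness of expansions now follow from (2). The preimage in $\fX_\alpha$ of a quasi-compact open substack of $\fM_\alpha$ lies in some $\fX_{\leq\tau}$. Monomials of larger type vanish there. In each degree there are only finitely many monomials of types $\leq\tau$, because $H^*(\fX_{\leq\tau},\varphi)$ is finite-dimensional in each degree.
\end{proof}

\begin{remark}
Zero-dimensional sheaves have the largest slope and are all semistable. So Theorem \ref{thm:PBW} shows that $\cH(S)$ is topologically free as a left module over the Hall algebra of zero-dimensional sheaves, which is the algebra of punctual Hecke operators of \cite{KV,MMSV}.
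\end{remark}

\begin{remark}
Theorem \ref{thm:compare} is not limited to moduli of objects in a category. For example, it applies to parabolic induction on the stack of $G$-local systems on a closed Riemann surface. On the other hand, our proof needs admissibility. It applies to a stack of complexes on $S$ only when that stack is known to be exhausted by quotient stacks.
\end{remark}

\appendix
\section{Euler classes and global charts}\label{app}

\subsection{Borel--Moore homology of half-spaces}
Let $B$ be a quotient of a scheme of finite type by a linear algebraic group. Let $E$ be a vector bundle on $B$, and $E'\subset E$ a subbundle of rank $r$. Let $s$ be a section of $E'$, with zero locus $Z$. The pullback of the Thom class of $E'$ is the localized Euler class in $H^{2r}_Z(B)$. Cap product with it gives $s^!\colon\omega_B\to\omega_Z[2r]$.

Let $\rho\colon E^\vee\to B$ be the projection, and let $N\subset E^\vee$ be the annihilator of $E'$. Put $A=\{\xi\in E^\vee\mid\Real\langle s,\xi\rangle\leq0\}$. Both $N$ and $\rho^{-1}Z$ are contained in $A$.

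\begin{lemma}\label{lem:half}
\begin{enumerate}
\item The morphism $\rho_*\omega_{\rho^{-1}Z}\to\rho_*\omega_A$ is an isomorphism.
\item With shifts omitted, the following composition is $(-1)^rs^!$:
\[
\omega_B\cong\rho_*\omega_N\longrightarrow\rho_*\omega_A\xleftarrow{\ \sim\ }\rho_*\omega_{\rho^{-1}Z}\cong\omega_Z.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed subset $C\subset E^\vee$ we have $\rho_*\omega_C=\mathcal Hom(\rho_!\Q_C,\omega_B)$. Over a point outside $Z$, the fibre of $A$ is a closed half-space, whose cohomology with compact support vanishes. Over $Z$, the sets $A$ and $\rho^{-1}Z$ coincide. So $\rho_!\Q_A\to\rho_!\Q_{\rho^{-1}Z}$ is an isomorphism. This proves (1).

The composition in (2) is dual to
\[
\Q_Z[-2\rk E]\cong\rho_!\Q_A\longrightarrow\rho_!\Q_N\cong\Q_B[2r-2\rk E].
\]
It is therefore the cap product with a class $\gamma\in H^{2r}_Z(B)$. By proper base change, $\gamma$ is compatible with pullback of the data $(E'\subset E,s)$. So is the localized Euler class. Hence we may assume that the data are universal. This means that $B=[W'/P]$, where $P\subset\mathrm{GL}(W)$ is the stabilizer of a subspace $W'\subset W$, and $s$ is the tautological section.

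In this case $H_Z^{2r}(B)$ is spanned by the Thom class, whose image $e(E')$ in $H^{2r}(B)$ is nonzero. The image of $\gamma$ in $H^{2r}(B)$ is the class of the restriction $\rho_!\Q_{E^\vee}\to\rho_!\Q_N$. This is the Euler class of $E^\vee/N=E'^\vee$, which equals $(-1)^re(E')$.
\end{proof}

\subsection{The lemma of Atiyah and Bott}
The following is a version of \cite[Proposition 13.4]{AB}.

\begin{lemma}\label{lem:AB}
Let a connected reductive group $L$ act on a scheme $Z$ of finite type, and let $\lambda$ be a central cocharacter acting trivially. Let $\cP$ be $\omega_Z$ or a shifted equivariant perverse sheaf. If $W$ is a representation of $L$ with $W_0=0$, then $e(W)$ acts injectively on $H^*_L(Z,\cP)$.
\end{lemma}

\begin{proof}
If $\lambda$ is trivial, then $W=0$ and there is nothing to prove. Otherwise put $\bar L=L/\lambda(\Gm)$. The complex $\cP$ descends to $[Z/\bar L]$; for a perverse sheaf this holds because $\lambda(\Gm)$ is connected. Let $z$ be the Chern class of a character of $L$ that is nontrivial on $\lambda$. By the Leray--Hirsch theorem, $H^*_L(Z,\cP)=H^*_{\bar L}(Z,\cP)[z]$ and $H^*(BL)=H^*(B\bar L)[z]$. The leading coefficient of $e(W)$ as a polynomial in $z$ is a nonzero rational multiple of the product of the $\lambda$-weights of $W$. It is therefore invertible.
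\end{proof}

\subsection{Global charts}
The first step below is an equivariant and derived form of Jouanolou's device \cite{J}.

\begin{lemma}\label{lem:chart}
For every quasi-smooth quotient stack $\fY$, there are affine bundles $\fY''\to\fY'\to\fY$ such that $\fY''$ is a chart.
\end{lemma}

\begin{proof}
Write $\fY=[\bR/G]$, and let $R$ be the truncation of $\bR$. Let $f\in\cO(R)$ be such that $R_f$ is affine. Consider the multiplicative spectral sequence
\[
H^i(R,\pi_j\cO_\bR)\Longrightarrow\pi_{j-i}\Gamma(\bR,\cO).
\]
The terms with $i>0$ are $f$-power torsion, and they vanish for $i>\dim R$. The differentials are derivations. Hence some power of $f$ survives and lifts to $\pi_0\Gamma(\bR,\cO)$.

Since $R$ is quasi-affine, we can choose finitely many such lifts whose nonvanishing loci cover $R$. Their $G$-translates span a finite-dimensional representation $M$. Choose a basis $f_1,\dots,f_l$ of $M$ consisting of translates, so that each $R_{f_i}$ is affine. As $G$ is reductive, the inclusion of $M$ comes from a surjection $M\otimes\cO\to\cO$ of vector bundles on $\fY$. The preimage of the section $1$ is an affine bundle $\fY'=[\bR'/G]$ over $\fY$. On the truncation $R'$, the $f_i$ generate the unit ideal, and each $R'_{f_i}$ is affine. So $\bR'$ is affine.

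Embed $\bR'$ equivariantly in a representation $V'$ as a closed derived subscheme. The embedding is quasi-smooth, so it has a normal bundle $\mathcal N$. Exact sequences of equivariant vector bundles on $\bR'$ split. In particular, $\mathcal N\oplus\mathcal N'\cong W\otimes\cO$ for some representation $W$ and some bundle $\mathcal N'$. Put
\[
\bR''=\Tot(\mathcal N)\subset\bR'\times W\subset V'\times W=:V,\qquad\fY''=[\bR''/G].
\]
The normal bundle of $\bR''$ in $V$ is an extension of the pullback of $\mathcal N$ by that of $\mathcal N'$. It is therefore isomorphic to $W\otimes\cO$.

Let $I$ be the homotopy fibre of $\cO(V)\to\cO(\bR'')$. Then $\pi_0I$ surjects onto $\pi_0$ of the conormal module $W^\vee\otimes\cO(\bR'')$. By reductivity, $W^\vee$ lifts equivariantly to $I$. The lift gives an equivariant map $s\colon V\to W$, together with an equivariant closed immersion $\bR''\to Z(s)$. This immersion is an isomorphism on cotangent complexes, so it is also open. The disjoint invariant closed subsets $R''$ and $Z(s)\setminus R''$ of $V$ are separated by an invariant function, equal to $1$ on the first and to $0$ on the second. Its nonvanishing locus is the required open set $U$.
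\end{proof}

\end{document}
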